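\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Ap}{\mathbb{A}^{p}}
\newcommand{\Apx}{\mathbb{A}^{p,\times}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\Of}{\mathfrak{O}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bsl}{\backslash}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\ab}{\mathrm{ab}}
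\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Lbar}{\overline{L}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\title[$p$-adic J-L and Laurent expansions]{The $p$-adic Jacquet-Langlands correspondence and Laurent expansions at supersingular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

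\begin{document}

\begin{abstract}
We show that $p$-adic modular forms embed, isometrically and equivariantly for the prime-to-$p$ adelic group, into continuous $p$-adic automorphic forms on the definite quaternion algebra of discriminant $p$. There is an embedding in the other direction once the functions of the reduced norm are divided out, and this quotient is necessary. These embeddings refine Howe's isomorphism between the two completed Hecke algebras. We deduce that every point of the completed Hecke algebra has an infinite dimensional quaternionic eigenspace. The results hold for all primes and all levels, without hypotheses on Galois representations, and after base change of the quaternion algebra to any totally real field. The proof takes a $p$-adic modular form, which need not be overconvergent, and expands it in Laurent series around the supersingular points.
\end{abstract}

\maketitle

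\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $F$ be a totally real field, and let $D$ be the base change to $F$ of the definite rational quaternion algebra of discriminant $p$. Thus $D$ is split at all finite places away from $p$, and it is split at $\pf\mid p$ exactly when $[F_\pf:\QQ_p]$ is even. The reader will lose none of the ideas by taking $F=\QQ$. Write $\Ap$ for the finite prime-to-$p$ ad\`eles of $F$, write $D_f$ for the finite ad\`eles of $D$, and identify $(D\otimes_F\Ap)^\times$ with $G=\GL_2(\Ap)$. Let $L=\breve{\QQ}_p$ be the completed maximal unramified extension of $\QQ_p$.

We compare two unitary representations of $G$ on $L$-Banach spaces. The first is the space of quaternionic $p$-adic automorphic forms,
\[ \Ac=\Cont(D^\times\bsl D_f^\times, L). \]
The second is the space $\VV$ of $p$-adic (Hilbert) modular forms of all tame levels in the sense of Serre and Katz, that is, the completion of classical forms for the supremum norm on $q$-expansions (\S\ref{ss.padic}).

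For $F=\QQ$, Serre \cite{Serre} proved that the same mod $p$ Hecke eigensystems occur in $\Ac$ and $\VV$, and Howe \cite{Howe} proved that the two spaces have the same completed Hecke algebra. Neither result produces a map from one space to the other. Our main result, Theorem \ref{thmA}, is that $\VV$ is a closed subrepresentation of $\Ac$, together with the best possible converse. Its main consequence, Theorem \ref{thmB}, is that every eigensystem of the completed Hecke algebra is realized by quaternionic eigenforms.

\subsection{The spectral correspondence}

Let $K\subset G$ be a compact open subgroup and let $\TT'\subset\ZZ[K\bsl G/K]$ be a subring of the double coset algebra. If $\TT'$ acts on a Banach space, its \emph{completion} is the closure of its image in the bounded operators, for the topology of pointwise convergence.

\begin{theorem}[Howe, the main theorem of \cite{Howe}]\label{thm.howe}
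For $F=\QQ$, the identity of $\TT'$ extends to a topological isomorphism between its completions acting on $\Ac^K$ and on $\VV^K$.
\end{theorem}

The dual of $\Ac^K$ is far from being finitely generated over the completed Hecke algebra. Thus faithfulness of the action does not guarantee that a given character has an eigenvector. Howe draws attention to this in \cite[\S1.3]{Howe}, where he states the expectation that an eigenvector always exists.

\subsection{A $p$-adic Jacquet-Langlands correspondence for representations}

\subsubsection{Embeddings}
Let $\Ac^\ab\subset\Ac$ be the subspace of functions that factor through the reduced norm. Let $\WW\subset\VV$ be the subspace of \emph{$p$-depleted} forms, those whose $q$-expansions involve only exponents prime to $p$ (\S\ref{ss.depleted}). Write $c_0(\WW)$ for the Banach space of null sequences in $\WW$.

\begin{maintheorem}\label{thmA}
Let $F$ be any totally real field and $p$ any prime.
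\begin{enumerate}
\item There is a $G$-equivariant isometric embedding $\VV\hookrightarrow\Ac$.
\item There is a $G$-equivariant isometric embedding $\Ac/\Ac^\ab\hookrightarrow\VV$. Every continuous $G$-equivariant linear map $\Ac\to\VV$ vanishes on $\Ac^\ab$.
\item There are $G$-equivariant maps $c_0(\WW)\to\Ac\to c_0(\WW)$ of norm one whose composite is the identity.
\end{enumerate}
\end{maintheorem}

By (2), the embedding in (1) cannot be improved to an isomorphism. Isometric embeddings are preserved by completed base change, so Theorem \ref{thmA} implies that an irreducible representation of $G$ over $\CC_p$ on which $\SL_2(\Ap)$ acts non-trivially embeds in $\VV\widehat{\otimes}\CC_p$ if and only if it embeds in $\Ac\widehat{\otimes}\CC_p$. This has the shape of the classical Jacquet-Langlands correspondence, but with no condition at $p$.

\subsubsection{Hecke algebras and eigenspaces}
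Let $\Oc$ be the ring of integers of $L$.

\begin{maintheorem}\label{thmB}
Let $F$ and $p$ be arbitrary, let $K\subset G$ be any compact open subgroup, and let $\TT'\subset\ZZ[K\bsl G/K]$ be a subring.
\begin{enumerate}
\item The completions of $\TT'$ acting on $\Ac^K$, $\VV^K$, and $\WW^K$ are the same topological ring $\TT$.
\end{enumerate}
Suppose now that $\TT'$ is commutative and contains the spherical Hecke operators at all but finitely many places.
\begin{enumerate}\setcounter{enumi}{1}
\item The $\Oc$-dual of the unit ball of $\Ac^K$ has a direct summand $\prod_{\mathbb{N}}P$, where $P$ is a finitely generated faithful module over $\TT\widehat{\otimes}_{\ZZ_p}\Oc$.
\item For every continuous character $\chi:\TT\to\CC_p$, the $\chi$-eigenspace in
\[ \Cont(D^\times\bsl D_f^\times/K,\CC_p) \]
is infinite dimensional.
\end{enumerate}
\end{maintheorem}

Part (1) contains Theorem \ref{thm.howe}, and part (3) proves Howe's expectation. Note that $p$ may be $2$ or wildly ramified in $F$, and that $\chi$ may be Eisenstein or residually Eisenstein. When all of the degrees $[F_\pf:\QQ_p]$ are even, the eigenspaces in (3) are non-zero unitary Banach representations of $\prod_{\pf\mid p}\GL_2(F_\pf)$.

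\subsubsection{Earlier work}
Isomorphisms of completed Hecke algebras for quaternion algebras were also obtained, after localization, by Emerton \cite[3.3.2]{EmertonICM} and Scholze \cite[Corollary 7.3]{Scholze}; see also \cite{EP}.

For $F=\QQ$, Howe constructed quaternionic eigenvectors from classical eigenforms in \cite{Howe} and from overconvergent eigenforms in \cite{HoweThesis}. In \cite[\S1.3]{Howe} he announced that this can be combined with work of Pan \cite{Pan} to give non-vanishing under hypotheses on the Galois representation. Pa\v{s}k\={u}nas \cite{Paskunas} proved a non-vanishing theorem for Shimura curves when $F_\pf=\QQ_p$ and the local residual representation is reducible and generic.

For more general $F_\pf$, the established route to non-vanishing is through patching and the flatness criterion of Gee and Newton \cite{GN}. This requires a bound on Gelfand-Kirillov dimension, which is proved in \cite{BHHMS, HuWang, DLH} for $p$ unramified in $F$ under Taylor-Wiles and genericity hypotheses. Where they apply, those methods give finer information than ours, and they apply to other quaternion algebras. Our arguments make no use of Galois representations.

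\subsubsection{What is not proved}
The embeddings of Theorem \ref{thmA} depend on choices; what is canonical is the family of transfer maps in Theorem \ref{thm.transfer}. We do not identify the representation of $(D\otimes\QQ_p)^\times$ on an eigenspace. For each $F$ we treat only the algebra $D$ above, because it is the one that uniformizes supersingular points. Finally, unlike \cite{Howe}, we use the classical Jacquet-Langlands correspondence, although not in the construction of the transfer maps.

\subsection{Laurent expansions}

Take $F=\QQ$. A $p$-adic modular form is a function on the Igusa tower over the ordinary locus, and in general it cannot be evaluated at any point with supersingular reduction. Modulo $p^n$, however, it is an algebraic function on an affine curve, so it has Laurent expansions at the missing supersingular points. These expansions lie in finite \'etale extensions of $(\Oc/p^n)((u))$ that depend only on the supersingular formal group. The quaternionic double coset parameterizes supersingular points with a trivialization of that formal group, and so each Laurent coefficient is a function on the double coset. We show that it is a continuous function. This gives a family of $G$-equivariant maps $\VV\to\Ac$ that separates points.

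Mod $p$, the leading Laurent coefficient is Serre's evaluation map \cite{Serre}. For overconvergent forms, Howe \cite[\S1.3]{Howe} has described a related pairing with distributions on the Lubin-Tate tower. The restriction of the Igusa tower to a punctured supersingular neighborhood is familiar from Igusa's monodromy theorem \cite[\S4.3]{Katz73}.

To assemble these maps into one embedding, we show that $\WW$ behaves like an injective object: maps into $\WW$ are the same as Whittaker functionals. This part draws on ideas from Emerton's Kirillov functor \cite[\S4.1]{EmertonLG}, from the local Langlands correspondence in families \cite{EH, Helm}, and from the completed Kirillov model of \cite{HoweKir}. We include proofs of the statements we need.

\subsection{Outline}

In \S\ref{s.prelim} we collect facts on Whittaker coinvariants and quaternionic forms. In \S\ref{s.modular} we recall the Igusa tower and its $q$-expansions, and we prove a finiteness property of $\WW$. The geometric core of the paper is \S\ref{s.laurent}, where we construct the transfer maps. Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{s.proofs}.

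\section{Preliminaries}\label{s.prelim}

\subsection{Numbers and groups}

Let $k=\overline{\mathbb{F}}_p$ be the residue field of $\Oc$. Let $\Lbar$ be the algebraic closure of $L$ in $\CC_p$, and fix an isomorphism $\Lbar\cong\CC$. Write $d=[F:\QQ]$, write $\df$ for the different of $F$, and put
\[ \of=\Oc_F\otimes\ZZ_{(p)},\qquad \Delta=\{\epsilon\in\of^\times : \epsilon \text{ is totally positive}\}. \]

The letter $v$ always denotes a finite place of $F$ not dividing $p$, and $S$ a finite set of such places. We write $\Oc_v$, $\pf_v$, and $q_v$ for the integers of $F_v$, the maximal ideal, and the size of the residue field. Let $K_v(n)\subset\GL_2(\Oc_v)$ be the principal congruence subgroup of level $\pf_v^n$, $n\geq0$. Put
\[ G_S=\prod_{v\in S}\GL_2(F_v),\qquad K^S=\prod_{v\notin S}\GL_2(\Oc_v), \]
and let $\TT^S$ be the spherical Hecke algebra away from $S$ and $p$, with coefficients in $\Oc$. We use the matrices
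\[ \bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bt(y)=\begin{pmatrix}1&0\\0&y^{-1}\end{pmatrix},\qquad\text{so that}\quad \bt(y)\bn(b)=\bn(yb)\bt(y). \]
Let $\psi=\prod\psi_v:\Ap\to\Oc^\times$ be a character with each $\psi_v$ trivial on $\Oc_v$ but not on $\pf_v^{-1}$; it will be specified in \S\ref{ss.qexp}. Its values are roots of unity of order prime to $p$, so $\psi(b)-1$ is either zero or a unit.

\subsection{Banach spaces}\label{ss.banach}

The norms on our $L$-Banach spaces take values in $p^{\ZZ}\cup\{0\}$. For such a space $X$ with unit ball $X^\circ$, put
\[ X_\infty=X/X^\circ,\qquad \overline{X}=X^\circ/p. \]
We identify $X^\circ/p^n$ with the $p^n$-torsion of $X_\infty$. Since $X^\circ=\Hom_\Oc(L/\Oc,X_\infty)$, linear maps $X\to X'$ of norm at most one are the same as $\Oc$-linear maps $X_\infty\to X'_\infty$. Isometric embeddings correspond to injective maps. We have $c_0(X)_\infty=X_\infty^{\oplus\mathbb{N}}$, and $(X/X')_\infty=X_\infty/X'_\infty$ for a closed subspace $X'$. We will therefore work mostly with torsion modules, on which $G$ will act smoothly.

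\subsection{Whittaker coinvariants}

Let $X$ be a smooth $\Oc[\GL_2(F_v)]$-module. The group $F_v$ is a union of compact open subgroups of pro-order prime to $p$, and $\Oc$ contains all roots of unity of order prime to $p$. As in \cite{BZ}, Fourier transform for $\bn(F_v)$ therefore identifies $X$ with the compactly supported sections of a sheaf on $F_v$, whose stalk at $y$ is
\[ X/\langle \bn(b)w-\psi_v(yb)w : b\in F_v,\ w\in X\rangle. \]
We write $X_{\psi_v}$ for the stalk at $1$. For $y\neq0$, the operator $\bt(y)$ identifies the stalk at $y$ with $X_{\psi_v}$. A vector is fixed by $\bn(\pf_v^{-a})$ if and only if it is supported in $\pf_v^a$.

Let $e_{v,n}$ be the operator that multiplies a section by the indicator function of the set of $y$ with valuation in $[-n,n]$. Let $\Phi_vX$ be the submodule of vectors that are supported in $\Oc_v^\times$ and fixed by $\bt(\Oc_v^\times)$. Note that $e_{v,0}$ maps $X^{\GL_2(\Oc_v)}$ into $\Phi_vX$.

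\begin{lemma}\label{lem.local}\hfill
\begin{enumerate}
\item The map $\Phi_vX\to X_{\psi_v}$ is bijective.
\item Suppose $X^{\SL_2(F_v)}=0$. Then $e_{v,n}$ is injective on $X^{K_v(n)}$, and $\Phi_vX\neq0$ unless $X=0$.
\item For $y\in F_v^\times$ there is a spherical Hecke operator $\tau_y$ at $v$, with coefficients in $\Oc$ and equal to $1$ if $y\in\Oc_v^\times$, such that $\bt(y)w$ and $\tau_yw$ have the same image in $X_{\psi_v}$ for all $w\in X^{\GL_2(\Oc_v)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An invariant section on $\Oc_v^\times$ is determined by its germ at $1$. Conversely, let $w\in X$ be fixed by $\bt(1+\pf_v^a)$, with $a\geq1$. Restrict $w$ to $1+\pf_v^a$ and sum its translates over $\Oc_v^\times/(1+\pf_v^a)$. This gives an element of $\Phi_vX$ with the same germ at $1$.

(2) A vector $w\in X^{K_v(n)}$ is supported in $\pf_v^{-n}$. If $e_{v,n}w=0$, it is supported in $\pf_v^{n+1}$, so it is fixed by $\bn(\pf_v^{-n-1})$. It is also fixed by the lower unipotent matrices with entry in $\pf_v^n$. These two groups generate $\SL_2(F_v)$, since after a diagonal conjugation the group they generate properly contains the maximal subgroup $\SL_2(\Oc_v)$. Hence $w=0$. If $\Phi_vX=0$, then all stalks away from $0$ vanish, so every $e_{v,n}$ is zero, and $X=0$.

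(3) For $y\notin\Oc_v$ take $\tau_y=0$. Put $\mathbf{s}(y)=\diag(y,1)=y\,\bt(y)$ and let $\varpi$ be a uniformizer. For $y\in\Oc_v$, the usual coset representatives for $T_v$ give
\[ \mathbf{s}(y)T_vw=q_v\,\mathbf{s}(\varpi y)w+\mathbf{s}(\varpi^{-1}y)S_vw \quad\text{in } X_{\psi_v}, \]
where $S_v$ is the action of the scalar $\varpi$. Since $q_v$ and $S_v$ are invertible, we conclude by induction on the valuation of $y$.
\end{proof}

Now let $X$ be a smooth $\Oc[G]$-module, and let $X_\psi$ be its largest quotient on which $\bn(\Ap)$ acts by $\psi$. It is the colimit of the corresponding quotients for compact open subgroups of $\Ap$, and these are cut out by projectors. Hence $X\mapsto X_\psi$ is exact. Let $\Phi_SX$ be the set of vectors in $X^{K^S}$ that lie in $\Phi_vX$ for all $v\in S$. It is a $\TT^S$-module. For $S\subset S'$ we have a map
\[ \delta=\prod_{v\in S'\smallsetminus S}e_{v,0}:\Phi_SX\to\Phi_{S'}X \]
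that commutes with $\TT^{S'}$ and with the projections to $X_\psi$.

\begin{definition}
$X$ is \emph{non-degenerate} if $X^{\SL_2(F_v)}=0$ for every $v$.
\end{definition}

\begin{lemma}\label{lem.global}
We have $X_\psi=\varinjlim_S\Phi_SX$. Suppose $X$ is non-degenerate. Then the maps $\delta$ and $\Phi_SX\to X_\psi$ are injective, and every non-zero $G_S$-submodule of $X^{K^S}$ contains a non-zero element of $\Phi_SX$. In particular, $X_\psi\neq0$ unless $X=0$.
\end{lemma}

\begin{proof}
Applying Lemma \ref{lem.local}(1) one place at a time identifies $\Phi_SX$ with the $\psi$-coinvariants of $X^{K^S}$ for $\prod_{v\in S}\bn(F_v)$. Every vector is fixed by some $K^S$, so the colimit surjects onto $X_\psi$.

Suppose $w\in\Phi_SX$ maps to zero in $X_\psi$. Then $w$ is killed by the $\psi$-projector of a group $\prod_{v\in S'}\pf_v^{-a}\times\prod_{v\notin S'}\Oc_v$ with $S'\supset S$. The second factor fixes $w$, so the projector of the first factor kills $w$. By the identification above for $S'$, we get $\delta w=0$.

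The remaining claims follow by applying Lemma \ref{lem.local}(2) one place at a time.
\end{proof}

\subsection{Quaternionic automorphic forms}\label{ss.quat}

Fix a supersingular elliptic curve $E_0/k$, and put
\[ B_0=E_0\otimes_\ZZ\Oc_F,\qquad \Of=\End(E_0)\otimes_\ZZ\of,\qquad D=\Of\otimes\QQ. \]
Then $D$ acts on the abelian variety $B_0$ up to isogeny. Fix an $\Ap$-linear isomorphism $\eta_0$ from $(\Ap)^2$ to the rational prime-to-$p$ Tate module $V^pB_0$. It identifies $(D\otimes_F\Ap)^\times$ with $G$.

Put $J_0=(\Of\otimes\ZZ_p)^\times$ and $J_r=1+p^r(\Of\otimes\ZZ_p)$ for $r\geq1$. Let $J_r^1\subset J_r$ be the subgroup of reduced norm one. Let $\Gamma_r=D^\times\cap J_r$, viewed as a subgroup of $G$; thus $\Gamma_0=\Of^\times$. Since $D^\times$ is dense in $(D\otimes\QQ_p)^\times$, we have an equality of finite sets $D^\times\bsl D_f^\times/J_rK=\Gamma_r\bsl G/K$. Restriction to $G$ therefore gives
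\begin{equation}\label{eq.A}
\Ac_\infty=\bigcup_{r,K}\{\text{functions }\Gamma_r\bsl G/K\to L/\Oc\},
\end{equation}
with $G$ acting by right translation. The next statement is a form of Ihara's lemma.

\begin{lemma}\label{lem.ihara}
The module $\Ac_\infty/\Ac^\ab_\infty$ is non-degenerate. In particular, $\Ac^\ab_\infty$ is the module of $\SL_2(\Ap)$-invariants in $\Ac_\infty$.
\end{lemma}

\begin{proof}
Suppose $h\in\Ac_\infty$ is $\SL_2(F_v)$-invariant modulo $\Ac_\infty^\ab$. Then $s\mapsto sh-h$ is a homomorphism from the perfect group $\SL_2(F_v)$ to $\Ac^\ab_\infty$, so $h$ is itself invariant. By strong approximation, $h$ factors through the reduced norm. Composing $h$ with a set-theoretic section of $L\to L/\Oc$ lifts it to $\Ac^\ab$.
\end{proof}

By a \emph{cuspidal representation of weight two} we mean a cuspidal automorphic representation $\pi$ of $\GL_2$ over $F$ whose archimedean components are all the weight two discrete series with trivial central character. It is unitary, and its central character has finite order. Its finite prime-to-$p$ part $\pi^p$ is an irreducible admissible representation of $G$ over $\Lbar$, with a unique Whittaker functional up to scalars \cite{JL}.

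Let $\Ac^\cl\subset\Ac$ be the span of the functions $jh-h$, for $j\in J_0^1$ and $h$ locally constant. It is $G$-stable. The density statement below is a simple relative of those in \cite[\S7]{Scholze} and \cite{EP}.

\begin{lemma}\label{lem.density}
The representation $\Ac^\cl\otimes_L\Lbar$ is a direct sum of representations $\pi^p$, with $\pi$ cuspidal of weight two. For every $K$, the space $(\Ac^\cl)^K$ is dense in $\Ac^K$. In particular, $\Ac^\cl$ is dense in $\Ac$.
\end{lemma}

\begin{proof}
The locally constant $\Lbar$-valued functions form a direct sum of automorphic representations of $D^\times$ that are trivial at infinity, and $j-1$ kills the one dimensional ones. The first claim thus follows from the classical correspondence \cite{JL}.

For the second, consider the profinite set $Z=\varprojlim_r Z_r$, where $Z_r=D^\times\bsl D_f^\times/J_rK$. The stabilizer in $J_0$ of the class of $x\in D_f^\times$ is the closure of the image of $x^{-1}D^\times x\cap J_0K$. Because $D$ is totally definite, this stabilizer is finite modulo the center of $(D\otimes\QQ_p)^\times$, so it meets $J_0^1$ in a finite group. Thus all orbits of $J_r^1$ on $Z$ are infinite.

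Fix $r,n\geq1$. By compactness, there is an $r'\geq r$ such that every $J_r^1$-orbit $\Omega$ in $Z_{r'}$ has at least $p^n$ elements. As $J_r^1$ is pro-$p$, the size $|\Omega|$ is divisible by $p^n$. For $z\in\Omega$, the function $1_\Omega-|\Omega|1_{\{z\}}$ lies in $(\Ac^\cl)^K$ and is congruent to $1_\Omega$ mod $p^n$. Every $\Oc$-valued function on $Z_r$ is an $\Oc$-linear combination of the functions $1_\Omega$, so we are done.
\end{proof}

\section{Igusa varieties and $p$-adic modular forms}\label{s.modular}

In \S\S\ref{ss.moduli}--\ref{ss.qexp} we put standard material into adelic form. The references are \cite{Rapoport}, \cite[Chapter I]{Katz78}, and \cite[\S\S4--5]{DR}; the adelic moduli problem is as in \cite[\S2]{Diamond}. There is no restriction on $p$ in these sources. In \S\ref{ss.depleted} we study the $p$-depleted forms.

\subsection{The moduli problem}\label{ss.moduli}

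In this subsection $K\subset G$ is a principal congruence subgroup of level at least $3$, and $m\geq0$.

\begin{definition}
$Y_{K,m}$ is the functor on locally noetherian $\Oc$-schemes that classifies quadruples $(B,\lambda,\eta,\varphi)$ up to prime-to-$p$ quasi-isogeny, where
\begin{enumerate}
\item $B$ is an abelian scheme of relative dimension $d$ with a map $\of\to\End(B)\otimes\ZZ_{(p)}$, whose Lie algebra is locally free of rank one over the tensor product of $\of$ with the structure sheaf,
\item $\lambda$ is an $\of$-linear prime-to-$p$ quasi-polarization,
\item $\eta$ is a level $K$ structure, that is, a $K$-orbit of $\Ap$-linear isomorphisms $(\Ap)^2\cong V^pB$, and
\item $\varphi:\mu_{p^m}\otimes\df^{-1}\hookrightarrow B[p^m]$ is an $\of$-linear closed immersion.
\end{enumerate}
\end{definition}

The group $G$ acts on the tower on the right by $\eta\mapsto\eta g$, and $\Delta$ acts by $\lambda\mapsto\epsilon\lambda$. After a choice of prime-to-$p$ roots of unity in $\Oc$, the Weil pairing defines a locally constant map
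\[ c:Y_{K,m}\to\Apx/\det K,\qquad c(xg)=c(x)\det g,\quad c(\epsilon x)=\epsilon\, c(x). \]
Its fibers are the classical moduli spaces with fixed polarization module and fixed pairing on the level structure. There are finitely many of them up to the action of $\Delta$.

\begin{theorem}[Rapoport, Deligne-Pappas, Ribet]\label{thm.irreducible}
Each fiber of $c$ is a smooth $\Oc$-scheme of finite type and relative dimension $d$, whose special fiber is non-empty and irreducible. For $m\geq1$, the scheme $Y_{K,m}\otimes\Oc/p^n$ is a finite \'etale $(\of/p^m)^\times$-torsor over the ordinary locus of $Y_{K,0}\otimes\Oc/p^n$.
\end{theorem}

Irreducibility is proved in \cite{Rapoport, DP} for $m=0$ and in \cite{Ribet} and \cite[\S4]{DR} for $m\geq1$. For $F=\QQ$ it is due to Igusa. Thus the components of $Y_{K,m,k}$ are indexed by $c$, and the ordinary locus is dense in $Y_{K,0,k}$.

\subsection{$p$-adic modular forms}\label{ss.padic}

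Consider Katz's ring
\[ \widetilde{V}=\varprojlim_n\varinjlim_{K,m}H^0(Y_{K,m}\otimes\Oc/p^n,\Oc_Y). \]
By flatness, it is $p$-adically complete and $p$-torsion free, and $\widetilde{V}/p^n$ injects into the $n$th term of the limit.

Let $\omega$ be the determinant of the bundle of invariant differentials. A \emph{classical form} is a $\Delta$-invariant section of $\omega^\kappa$ on $Y_{K,m,L}$, for some $\kappa\geq0$, $K$, and $m$. If $F=\QQ$ we require it to be holomorphic at the cusps. For fixed $\kappa$, $K$, and $m$, these form a finite dimensional space. Since $\varphi$ trivializes $\omega$ modulo $p^m$, each classical form defines an element of $\widetilde{V}[1/p]$, compatibly with the action of $G$.

\begin{definition}
$\VV$ is the closure in $\widetilde{V}[1/p]$ of the span of the classical forms. Its unit ball is $\VV^\circ=\VV\cap\widetilde{V}$.
\end{definition}

For $F=\QQ$, Katz's density theorem \cite[Theorem 2.1]{Katz75} shows that this is the completed base change to $L$ of the space used in \cite{Howe}.

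An element of $\VV^\circ/p^n$ is a $\Delta$-invariant function on some $Y_{K,m}\otimes\Oc/p^n$. Both $X=\VV_\infty$ and $X=\Ac_\infty$ are countable unions of images of finite dimensional spaces of classical (respectively, locally constant) forms. Hence they are smooth $\Oc[G]$-modules, they are countably generated over $\Oc$, and
\begin{equation}\label{eq.finite}
\text{for $w\in X$ and $S$ large enough, $\TT^Sw$ has finite length over $\Oc$.}
\end{equation}

\subsection{$q$-expansions}\label{ss.qexp}

The Tate object $(\mathbb{G}_m\otimes\df^{-1})/q^{\Oc_F}$ has a canonical $\lambda$ and $\varphi$. We give its integral prime-to-$p$ Tate module a basis $e_1,e_2$, where $e_1$ generates the Tate module of the torus and $e_2$ is given by the roots $q^{1/N}$. Write $x_\infty$ for the resulting point of the tower. Evaluation at $x_\infty$ gives the $q$-expansion
\[ f(q)=\sum_\xi a_\xi(f)q^\xi\qquad(f\in\VV), \]
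where $\xi$ runs over $0$ and the totally positive elements of $\of$. Each $a_\xi$ has norm at most one, so it also defines a map $\VV_\infty\to L/\Oc$.

\begin{proposition}\label{prop.qexp}\hfill
\begin{enumerate}
\item There is a character $\psi$ as in \S\ref{s.prelim} such that, for $b\in\Ap$ and $\epsilon\in\Delta$,
\[ a_\xi(\bn(b)f)=\psi(\xi b)a_\xi(f),\qquad a_\xi(\bt(\epsilon)f)=a_{\epsilon\xi}(f). \]
\item Let $f\in\overline{\VV}$, $g\in G$, and $a\in k$. If $(gf)(q)=a$, then $f$ equals $a$ on the component containing $x_\infty g$. In particular, for $f\in\VV$,
\[ \|f\|=\sup\{|a_\xi(\bt(y)f)| : \xi\in\of,\ y\in\Apx\}. \]
\item There is a $G$-equivariant operator $\mathrm{Fr}$ on $\VV$, of norm at most one, with $(\mathrm{Fr}f)(q)=(g_0f)(q^p)$, where $g_0=\diag(p,1)\in G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Pairing $e_1$ with the character group $\Oc_F$ of the torus defines a character $\psi$ of $\Ap$ of the stated conductor. The substitution $q^\xi\mapsto\psi(\xi b)q^\xi$ changes the periods by prime-to-$p$ torsion points, and the substitution $q^\xi\mapsto q^{\epsilon\xi}$ replaces $q^{\Oc_F}$ by $q^{\epsilon\Oc_F}$. In each case the identity of the torus induces a prime-to-$p$ quasi-isogeny back to the Tate object. It preserves $\varphi$, $e_1$, and the $\Delta$-orbit of $\lambda$. It sends $e_2$ to $e_2+be_1$ in the first case and to $\epsilon e_2$ in the second. The substitutions therefore compute the $q$-expansions of $\bn(b)f$ and $\bt(\epsilon^{-1})f$.

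(2) The first claim is the $q$-expansion principle, which applies by Theorem \ref{thm.irreducible}. The second follows because every component contains a point $x_\infty\bt(y)$.

(3) This is Katz's Frobenius \cite[1.11]{Katz78}. It is pullback along the maps $Y_{K,m+1}\to Y_{K,m}$ that divide $B$ by $\varphi(\mu_p\otimes\df^{-1})$, so it commutes with $G$ and preserves classical forms. On the Tate object the quotient map is induced by the $p$th power map of the torus. It replaces $q$ by $q^p$, and sends $e_1,e_2$ to $pe_1,e_2$.
\end{proof}

\subsection{$p$-depleted forms}\label{ss.depleted}

\begin{definition}
$\WW=\{f\in\VV : a_\xi(gf)=0\text{ for all }g\in G\text{ and all }\xi\notin\Delta\}$.
\end{definition}

This is a closed subrepresentation of $\VV$, and $a_1$ defines a map $(\WW_\infty)_\psi\to L/\Oc$. The next lemma is a version, at arbitrary level, of the usual duality between $q$-expansions and Hecke algebras.

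\begin{lemma}\label{lem.W}\hfill
\begin{enumerate}
\item If $f\in\WW_\infty$ and $a_1(\bt(y)f)=0$ for all $y\in\Apx$, then $f=0$. The module $\WW_\infty$ is non-degenerate.
\item For each $\Oc$-algebra map $\TT^S\to k$, the corresponding eigenspace in $\Phi_S\WW_\infty$ has dimension at most one over $k$.
\item Let $K=K^S\prod_{v\in S}K_v(n)$. There are finitely many $y_1,\dots,y_s\in\prod_{v\in S}F_v^\times$ such that the following map is injective:
\[ (\WW_\infty)^K\to\Hom_\Oc(\TT^S,L/\Oc)^s,\qquad f\mapsto\big(\tau\mapsto a_1(\bt(y_i)\tau f)\big)_i. \]
\item There is a $G$-equivariant isometric embedding $c_0(\WW)\hookrightarrow\VV$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coefficient $a_\xi(\bt(y)f)$ is zero for $\xi\notin\Delta$, and it equals $a_1(\bt(\xi y)f)$ for $\xi\in\Delta$. So the first claim follows from Proposition \ref{prop.qexp}(2). If $f$ is fixed by $\bn(F_v)$, then $a_1(\bt(y)f)$ is killed by $\psi(yb)-1$ for all $b\in F_v$. It is therefore zero, and so $f=0$.

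For (2) and (3), let $f$ be fixed by $K^S$, let $y\in\Apx$, and write $y_S$ for the part of $y$ at $S$. By Lemma \ref{lem.local}(3),
\begin{equation}\label{eq.kirillov}
a_1(\bt(y)f)=a_1(\bt(y_S)\tau f),\qquad \tau=\prod_{v\notin S}\tau_{y_v}\in\TT^S.
\end{equation}
If $f\in\Phi_S\WW_\infty$, the right side is $a_1(\tau f)$ when $y_S$ is a unit and is zero otherwise. By (1), an eigenvector in $\Phi_S\WW_\infty$ is thus determined by its eigenvalues and $a_1(f)$. This proves (2).

(3) Let $U$ be the compact set of $y_S$ whose valuations all lie in $[-n,n]$. Let the $y_i$ represent $U$ modulo the open subgroup of $y_S$ with $\bt(y_S)\in K$. Suppose $f$ is in the kernel, and put $e=\prod_{v\in S}e_{v,n}$. Then
\[ a_1(\bt(y)ef)=1_U(y_S)\,a_1(\bt(y)f), \]
which vanishes for all $y$ by \eqref{eq.kirillov}. So $ef=0$ by (1). Applying Lemma \ref{lem.local}(2) one place at a time gives $f=0$.

(4) Send $(f_i)_{i\geq0}$ to $\sum\mathrm{Fr}^if_i$. For $g\in G$, the $q$-expansion of $g\,\mathrm{Fr}^if_i$ is $(g_0^igf_i)(q^{p^i})$, which is supported on $p^i\Delta$. These sets are disjoint, so the map is an isometry by Proposition \ref{prop.qexp}(2).
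\end{proof}

\begin{lemma}\label{lem.classical}
There is a $G$-stable subspace $\Ac'\subset\Ac$ such that $(\Ac')^K$ is dense in $\Ac^K$ for all $K$, and such that $\Ac'\otimes_L\Lbar$ is a direct sum of irreducible admissible representations, each of which has a unique Whittaker functional up to scalars and embeds in $\WW\otimes_L\Lbar$.
\end{lemma}

\begin{proof}
Over $\Lbar\cong\CC$, the classical cusp forms with $\kappa=2$ on $Y_{K,m}$ are the adelic cusp forms of parallel weight two whose level at $p$ is the group $K_1(p^m)$ of matrices congruent to $\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$ mod $p^m$. The action of $G$ differs from the unitary one by the character $|\det|^j$ coming from the Kodaira-Spencer isomorphism, where $j$ is a fixed integer. Up to a non-zero factor, $a_\xi(gf)$ is the value of the finite Whittaker function of $f$ at $\bt(\xi)g$, with $\xi$ embedded at all finite places.

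Let $\pi$ be cuspidal of weight two. The Kirillov model of $\pi_p$ contains all compactly supported locally constant functions. So there is a vector $w\in\pi_p$ whose Whittaker function, restricted along $\bt$, is the indicator function of $(\of\otimes\ZZ_p)^\times$. It is fixed by $\bt((\of\otimes\ZZ_p)^\times)$ and $\bn(\of\otimes\ZZ_p)$, and hence by $K_1(p^m)$ for $m$ large. The forms in $w\otimes\pi^p$ are $p$-depleted. Thus $\pi^p\otimes|\det|^j$ embeds in $\WW\otimes\Lbar$.

The character $\nu(x)=|\Nrd x|\cdot N_{F/\QQ}(\Nrd x_p)$ of $D_f^\times$ is continuous, trivial on $D^\times$, and valued in $\ZZ_p^\times$. It restricts to $|\det|$ on $G$. By Lemma \ref{lem.density}, we may take $\Ac'=\nu^j\Ac^\cl$.
\end{proof}

\section{Laurent expansions at supersingular points}\label{s.laurent}

In this section we construct the transfer maps $\VV\to\Ac$. We define the expansions in \S\ref{ss.local} and prove in \S\ref{ss.continuity} that they vary continuously. The main result is Theorem \ref{thm.transfer}.

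\subsection{The local Igusa tower}\label{ss.local}

A totally positive generator of $\df^{-1}\of$ defines a prime-to-$p$ quasi-polarization $\lambda_0$ of $B_0$. Its Rosati involution is the standard involution of $D$, so $\gamma^*\lambda_0=\Nrd(\gamma)\lambda_0$ for $\gamma\in D^\times$. The Lie algebra of $B_0$ is free over $\of\otimes k$. Thus $x_0=(B_0,\lambda_0,\eta_0)$ is a $k$-point of the tower $(Y_{K,0})_K$.

Let $(R,\mf)$ be the universal deformation ring of $(B_0,\lambda_0)$ with its $\of$-action. Let $(\Bf,\lambda,\beta)$ be the universal deformation, where $\beta:B_0\to\Bf_k$ is the identification of the special fiber. Let $\eta$ be the unique lift of $\eta_0$. For any $g\in G$, the triple $(\Bf,\lambda,\eta g)$ identifies $R$ with the completed local ring of $Y_{K,0}$ at $x_0g$. In particular $R\cong\Oc[[u_1,\dots,u_d]]$, and we may regard $\Bf$ as an abelian scheme over $\Spec R$.

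Let $\Ha\in R$ lift the Hasse invariant, written in some basis of $\omega^{p-1}$. It is non-zero mod $p$, because the ordinary locus is dense. For $m,n\geq1$, the level structures $\varphi$ of level $p^m$ on $\Bf$ mod $p^n$ are represented by a faithfully flat finite \'etale algebra $\Kc_{m,n}$ over $(R/p^n)[1/\Ha]$. Put
\[ \Kc_\infty=\varinjlim_{m,n}\Kc_{m,n}, \]
where the transition maps in $n$ are multiplication by $p$. All transition maps are injective and $R$-linear.

\begin{definition}
For $g\in G$, the \emph{Laurent expansion at $x_0g$} is the map
\[ \ev_g:\VV_\infty\to\Kc_\infty,\qquad \ev_gf=f(\Bf,\lambda,\eta g,\varphi), \]
where $\varphi$ is the universal level structure.
\end{definition}

By definition, $\ev_g(g'f)=\ev_{gg'}f$.

\begin{lemma}\label{lem.expansion}
Let $f\in\overline{\VV}$ be a function on $Y_{K,m,k}$, with $m\geq1$. Then $\ev_gf=0$ if and only if $f$ vanishes on the component with invariant $c(x_0)\det g$. In particular, the kernel of $\ev_g$ on $\overline{\VV}$ depends only on $\det g$, and the maps $\ev_g$ have no common kernel on $\VV_\infty$.
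\end{lemma}

\begin{proof}
The map $\Spec\Kc_{m,1}\to Y_{K,m,k}$ is a base change of $\Spec R\to Y_{K,0}$, so it is flat. Its source is non-empty. It lands in the stated component, which is an integral scheme by Theorem \ref{thm.irreducible}. Its image therefore contains the generic point of that component.
\end{proof}

Let $\gamma\in\Gamma_0$. Then $(\Bf,\Nrd(\gamma)^{-1}\lambda,\beta\gamma)$ is another deformation of $(B_0,\lambda_0)$, up to prime-to-$p$ quasi-isogeny. It is classified by an automorphism $\sigma_\gamma$ of $R$. Thus there is a unique prime-to-$p$ quasi-isogeny
\[ \tilde\gamma:\sigma_\gamma^*\Bf\to\Bf \]
lifting $\gamma$. It carries $\sigma_\gamma^*\lambda$ to $\Nrd(\gamma)^{-1}\lambda$ and $\sigma_\gamma^*\eta$ to $\eta\gamma$. Extend $\sigma_\gamma$ to each $\Kc_{m,n}$, and so to $\Kc_\infty$, by requiring that $\tilde\gamma$ carry $\sigma_\gamma^*\varphi$ to $\varphi$. Since $\Nrd\gamma\in\Delta$ and our forms are $\Delta$-invariant, we obtain
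\begin{equation}\label{eq.equivariance}
\ev_{\gamma g}f=\sigma_\gamma(\ev_gf)\qquad(\gamma\in\Gamma_0,\ g\in G,\ f\in\VV_\infty).
\end{equation}

\subsection{Continuity}\label{ss.continuity}

The action of $\Gamma_0$ on $\Kc_{m,n}$ is not smooth. The point of the next lemma is that it is continuous for the $\mf$-adic topology once the order of the pole is bounded.

\begin{lemma}\label{lem.continuity}
Every finite subset of $\Kc_{m,n}$ lies in a finitely generated $R$-submodule $\Lc$ with the following properties. It is stable under all $\sigma_\gamma$, and for each $N$ there is an $r$ such that $\sigma_\gamma$ is the identity on $\Lc/\mf^N\Lc$ for all $\gamma\in\Gamma_r$.
\end{lemma}

\begin{proof}
Let $C$ be the Cartier dual of $\Bf[p^m]$ over $R/p^n$, and let $Q$ be its coordinate ring, a finite free $R/p^n$-module. Through $\tilde\gamma$, each $\sigma_\gamma$ acts semilinearly on $Q$.

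After inverting $\Ha$, the group $C$ has a maximal \'etale quotient $C^{\mathrm{\acute{e}t}}$. By duality, a level structure $\varphi$ is the same as a generator of $C^{\mathrm{\acute{e}t}}$ over $\of/p^m$. So $\Spec\Kc_{m,n}$ is open and closed in $C^{\mathrm{\acute{e}t}}$. Extension by zero followed by pullback to $C$ gives an $R$-linear injection
\[ \Kc_{m,n}\hookrightarrow Q[1/\Ha] \]
that commutes with the $\sigma_\gamma$.

We first claim that, for each $N$ and for $r$ large, $\Gamma_r$ acts trivially on $R/\mf^N$ and on $Q/\mf^NQ$. By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz81}, there is an $a$ such that every element of $p^a\Of$ lifts uniquely to $\End(\Bf_{R/\mf^N})\otimes\ZZ_{(p)}$. If $r\geq a+m$, then $\gamma\in\Gamma_r$ has the form $1+p^mz$ with $z\in p^a\Of$. It thus lifts to a prime-to-$p$ self-quasi-isogeny $\gamma'$ of $\Bf_{R/\mf^N}$ that is the identity on the $p^m$-torsion. Modulo $\mf^N$, this lift is an isomorphism of deformations
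\[ (\Bf,\lambda,\beta)\cong(\Bf,\Nrd(\gamma)^{-1}\lambda,\beta\gamma), \]
since the compatibilities can be checked on the special fiber. Hence $\sigma_\gamma\equiv1$ and $\tilde\gamma\equiv\gamma'$ modulo $\mf^N$, which proves the claim.

Next we treat the denominators. For $\gamma\in\Gamma_0$ we have $\sigma_\gamma(\Ha)\equiv u\,\Ha$ mod $p$ for some $u\in R^\times$. The $\mf$-adic order is a valuation on the regular local ring $R/p$. If we apply the claim with $N$ increased by the order of $\Ha$, we find that for $r$ large and $\gamma\in\Gamma_r$ we may take $u\in1+\mf^N$. Put $H=\Ha^{p^n}$, so that $\sigma_\gamma(H)=u^{p^n}H$ in $R/p^n$. It follows that each module $Q_i=H^{-i}Q$ is stable under all $\sigma_\gamma$, and that $\Gamma_r$ acts trivially on $Q_i/\mf^NQ_i$ for $r$ large.

Finally, take $\Lc=\Kc_{m,n}\cap Q_i$ with $i$ large. By the Artin-Rees lemma, for each $N$ there is an $N'$ with $\Lc\cap\mf^{N'}Q_i\subset\mf^N\Lc$. So $\Lc$ has the required properties.
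\end{proof}

\begin{definition}
An $\Oc$-linear map $\ell:\Kc_\infty\to L/\Oc$ is a \emph{continuous functional} if, for every finitely generated $R$-submodule $\Lc\subset\Kc_\infty$, it vanishes on $\mf^N\Lc$ for some $N$.
\end{definition}

The model to keep in mind is the extraction of a coefficient from a Laurent series.

\begin{lemma}\label{lem.functionals}
The continuous functionals separate the points of $\Kc_\infty$.
\end{lemma}

\begin{proof}
The $R$-module $E=\varinjlim_N\Hom_\Oc(R/\mf^N,L/\Oc)$ is the injective hull of the residue field of $R$, so it is an injective cogenerator. Given $0\neq w\in\Kc_\infty$, choose an $R$-linear map $\Kc_\infty\to E$ that does not kill $w$. Composing it with evaluation at a suitable element of $R$ gives an $\ell$ with $\ell(w)\neq0$. It is continuous because every finitely generated submodule of $E$ is killed by a power of $\mf$.
\end{proof}

\subsection{The transfer maps}

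\begin{theorem}\label{thm.transfer}
For each continuous functional $\ell$, the formula
\[ (\JL_\ell f)(g)=\ell(\ev_gf)\qquad(g\in G) \]
defines a $G$-equivariant map $\JL_\ell:\VV_\infty\to\Ac_\infty$, or equivalently a $G$-equivariant map $\VV\to\Ac$ of norm at most one. Moreover:
\begin{enumerate}
\item The maps $\JL_\ell$ have no common kernel on $\VV_\infty$.
\item If $f\in\overline{\VV}$ is not fixed by $\SL_2(\Ap)$, then the forms $\JL_\ell f$ span an infinite dimensional subspace of $\overline{\Ac}/\overline{\Ac^\ab}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be a function on $Y_{K,m}\otimes\Oc/p^n$. Then $\JL_\ell f$ is right $K$-invariant. Choose $\Lc$ as in Lemma \ref{lem.continuity} containing $\ev_gf$ for $g$ in a set of representatives of the finite set $\Gamma_0\bsl G/K$. By \eqref{eq.equivariance}, it contains $\ev_gf$ for every $g$. Choose $N$ with $\ell(\mf^N\Lc)=0$, and then $r$ as in the lemma. By \eqref{eq.equivariance} again, $\JL_\ell f$ is left $\Gamma_r$-invariant. So it lies in $\Ac_\infty$ by \eqref{eq.A}. Equivariance follows from $\ev_g(g'f)=\ev_{gg'}f$. Part (1) follows from Lemmas \ref{lem.expansion} and \ref{lem.functionals}.

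For (2), suppose the span is finite dimensional. Elements of $\overline{\Ac^\ab}$ are functions of $\det g$. Hence there is an $r\geq1$ such that all of the functions $\JL_\ell f$ are left invariant under the elements of $\Gamma_r$ of reduced norm one. Take the element
\[ \gamma=(1-p^rz)^{-1}(1+p^rz), \]
where $z\in\Of$ is non-zero of reduced trace zero. It is not central in $D$, so its component in each $\SL_2(F_v)$ is not central. By Lemma \ref{lem.functionals},
\begin{equation}\label{eq.fixed}
\ev_{\gamma g}f=\ev_gf\quad\text{for all }g\in G.
\end{equation}

Fix $g$, and let $I$ be the kernel of $\ev_g$ on $\overline{\VV}$. By Lemma \ref{lem.expansion}, $I$ is also the kernel of $\ev_{gs}$ for every $s\in\SL_2(\Ap)$. In particular, it is stable under $\SL_2(\Ap)$. Let $\Sigma\subset\SL_2(\Ap)$ be the stabilizer of the class of $f$ in $\overline{\VV}/I$. It is an open subgroup.

Applying \eqref{eq.fixed} to $gs$ shows that $(gs)^{-1}\gamma(gs)\in\Sigma$ for all $s$. Thus $\Sigma$ contains the normal subgroup of $\SL_2(\Ap)$ generated by $g^{-1}\gamma g$. Each $\SL_2(F_v)$ is perfect and is simple modulo its center. Taking commutators with it, we see that this normal subgroup contains $\SL_2(F_v)$. As $\Sigma$ is open, we get $\Sigma=\SL_2(\Ap)$.

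So $\ev_g(sf-f)=0$ for all $s\in\SL_2(\Ap)$ and all $g\in G$. By Lemma \ref{lem.expansion}, $f$ is fixed by $\SL_2(\Ap)$.
\end{proof}

Write $\VV_\infty^\ab$ for the $\SL_2(\Ap)$-invariants in $\VV_\infty$.

\begin{corollary}\label{cor.ab}
If $f\in\VV_\infty$ is not in $\VV_\infty^\ab$, then $\JL_\ell f\notin\Ac_\infty^\ab$ for some $\ell$. The module $\VV_\infty/\VV_\infty^\ab$ is non-degenerate. There is an $\ell_0$ such that $\JL_{\ell_0}$ is injective on $\VV_\infty^\ab$.
\end{corollary}

\begin{proof}
For the first claim, apply Theorem \ref{thm.transfer}(1) to a non-zero element $sf-f$ with $s\in\SL_2(\Ap)$. The second claim then follows from Lemma \ref{lem.ihara}.

For the third, choose $\ell_0$ that does not vanish on the constants $k\subset\Kc_{1,1}$. Let $f\in\overline{\VV}$ be non-zero and fixed by $\SL_2(\Ap)$. By Proposition \ref{prop.qexp}(1), every $gf$ has constant $q$-expansion. By Proposition \ref{prop.qexp}(2), $f$ is constant on each component. So $\ev_gf$ is a non-zero constant for some $g$, and $\JL_{\ell_0}f\neq0$.
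\end{proof}

\section{The $p$-adic Jacquet-Langlands correspondence}\label{s.proofs}

In \S\ref{ss.into-A} we use the transfer maps to embed $c_0(\WW)$ in $\Ac$. In \S\ref{ss.into-W} we construct maps to $c_0(\WW)$ from Whittaker functionals. The two are combined in \S\ref{ss.proofA} and \S\ref{ss.proofB} to prove the main theorems.

\subsection{Embedding the $p$-depleted forms}\label{ss.into-A}

\begin{proposition}\label{prop.iota}
There is a $G$-equivariant injection $\iota:\WW_\infty^{\oplus\mathbb{N}}\to\Ac_\infty$.
\end{proposition}

\begin{proof}
Call two $\Oc$-algebra maps $\TT^{S_1}\to k$ and $\TT^{S_2}\to k$ equivalent if they agree on $\TT^S$ for $S$ large. For an equivalence class $\theta$, let $\WW_\theta\subset\WW_\infty$ consist of the elements that, for all large $S$, are generalized eigenvectors for $\TT^S$ with character $\theta$. It is $G$-stable, since each $g\in G$ lies in $G_SK^S$ for $S$ large. By \eqref{eq.finite}, we have $\WW_\infty=\bigoplus_\theta\WW_\theta$. Generalized eigenvectors for distinct characters are also independent in $\Ac_\infty$. It therefore suffices to embed each non-zero $\WW_\theta^{\oplus\mathbb{N}}$.

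Let $Z\subset\WW_\theta^{\oplus\mathbb{N}}$ be a non-zero $G$-submodule. For all large $S$, the $\theta$-eigenspace of $\TT^S$ in $Z^{K^S}$ is a non-zero $G_S$-module. Since $Z$ is non-degenerate, Lemma \ref{lem.global} shows that $\Phi_SZ$ contains a non-zero $\theta$-eigenvector. Applying this to a single copy of $\WW_\theta$, we fix a set $S_0$ and a non-zero $\theta$-eigenvector $f\in\Phi_{S_0}\WW_\theta$. Note that $pf=0$.

For $S\supset S_0$, the vector $\delta f$ is non-zero, so it spans the $\theta$-eigenspace of $\Phi_S\WW_\infty$ by Lemma \ref{lem.W}(2). We conclude that every non-zero $Z$ contains, for some $S$, a vector
\begin{equation}\label{eq.socle}
(c_i\,\delta f)_{i\in\mathbb{N}}\qquad\text{with }0\neq(c_i)\in k^{\oplus\mathbb{N}}.
\end{equation}

Since $\WW_\infty$ is non-degenerate, Theorem \ref{thm.transfer}(2) applies to $f$. Choose continuous functionals $\ell_i$, $i\in\mathbb{N}$, such that the $\JL_{\ell_i}f$ are linearly independent in $\overline{\Ac}/\overline{\Ac^\ab}$. Define
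\[ \WW_\theta^{\oplus\mathbb{N}}\to\Ac_\infty,\qquad(f_i)_i\mapsto\sum_i\JL_{\ell_i}f_i. \]
If the kernel were non-zero, it would contain a vector \eqref{eq.socle}. We would then have $\delta(\sum c_i\JL_{\ell_i}f)=0$. But $\delta$ is injective on $\Phi_{S_0}(\Ac_\infty/\Ac_\infty^\ab)$ by Lemmas \ref{lem.global} and \ref{lem.ihara}, so this contradicts the choice of the $\ell_i$.
\end{proof}

\subsection{Maps to the $p$-depleted forms}\label{ss.into-W}

We apply $a_1$ to $\WW_\infty^{\oplus\mathbb{N}}$ coordinatewise. By Lemma \ref{lem.W}(1), a $G$-equivariant map $\rho$ from any $\Oc[G]$-module to $\WW_\infty$ or $\WW_\infty^{\oplus\mathbb{N}}$ is determined by $a_1\circ\rho$.

\begin{proposition}\label{prop.whittaker}
Let $X$ be $\Ac_\infty$ or $\VV_\infty$. Every $\Oc$-linear map $\mu:X_\psi\to(L/\Oc)^{\oplus\mathbb{N}}$ has the form $a_1\circ\rho$ for a unique $G$-equivariant map $\rho:X\to\WW_\infty^{\oplus\mathbb{N}}$.
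\end{proposition}

\begin{proof}
We begin with a single functional $(\Ac_\infty)_\psi\to L/\Oc$. It corresponds to a linear form $\mu:\Ac\to L$ of norm at most one with $\mu(\bn(b)h)=\psi(b)\mu(h)$. Consider the two $G$-equivariant maps to the Banach space of bounded functions on $G$ given by
\[ h\mapsto\big(g\mapsto\mu(gh)\big)\quad(h\in\Ac),\qquad f\mapsto\big(g\mapsto a_1(gf)\big)\quad(f\in\WW). \]
The first has norm at most one. The second is an isometry by Lemma \ref{lem.W}(1), so its image is closed.

Let $\sigma$ be an irreducible summand of $\Ac'\otimes\Lbar$, as in Lemma \ref{lem.classical}. The first map sends $\sigma$ into its Whittaker model. By uniqueness, this model is the image under the second map of a copy of $\sigma$ in $\WW\otimes\Lbar$. So for $h\in\Ac'$, the function $g\mapsto\mu(gh)$ comes from $\WW\otimes\Lbar$. Applying an $L$-linear retraction $\Lbar\to L$ shows that it comes from $\WW$. By density, the same holds for all $h\in\Ac$. This gives a $G$-equivariant map $\rho:\Ac\to\WW$ of norm at most one with $a_1\rho=\mu$.

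Now let $X$ be either module, let $w\in X$, and put $X'=\Oc[G]w$. We claim that $X'_\psi$ has finite length and that the injection
\begin{equation}\label{eq.duality}
\Hom_G(X',\WW_\infty)\to\Hom_\Oc(X'_\psi,L/\Oc),\qquad\rho\mapsto a_1\rho,
\end{equation}
is bijective. Choose $S$ and $K$ as in Lemma \ref{lem.W}(3) such that $K$ fixes $w$ and $\TT^Sw$ has finite length. A map $\rho$ is determined by $\rho(w)$, which is $K$-invariant and killed by the annihilator of $w$ in $\TT^S$. By that lemma, the source of \eqref{eq.duality} has finite length. Comparing lengths, the claim will follow once we show that the image of \eqref{eq.duality} separates the points of $X'_\psi$.

For $X=\Ac_\infty$, this follows from the case already treated, because $X'_\psi\subset X_\psi$. Let $X=\VV_\infty$. By Lemma \ref{lem.global}, a non-zero class in $X'_\psi$ is represented by some $f\in\Phi_SX'$. This $f$ is not fixed by $\bn(\Ap)$, since its class is non-zero. By Corollary \ref{cor.ab}, some $\JL_\ell f$ is non-zero in $\Phi_S(\Ac_\infty/\Ac_\infty^\ab)$. By Lemmas \ref{lem.global} and \ref{lem.ihara}, it has non-zero image in $(\Ac_\infty/\Ac_\infty^\ab)_\psi$, and hence in $(\Ac_\infty)_\psi$. So there is a $\rho:\Ac_\infty\to\WW_\infty$ with $a_1(\rho\,\JL_\ell f)\neq0$. This proves the claim.

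Finally, let $\mu=(\mu_i)_i$ be as in the statement. By the claim, for each $w\in X$ and each $i$ there is a unique $\rho_i(w)\in\WW_\infty$ with
\[ a_1(g\rho_i(w))=\mu_i(gw)\quad\text{for all }g\in G. \]
By uniqueness, $\rho_i$ is linear and $G$-equivariant. Since $X'_\psi$ has finite length, all but finitely many $\mu_i$ vanish on it, so all but finitely many $\rho_i(w)$ are zero. We take $\rho=(\rho_i)_i$.
\end{proof}

\begin{corollary}\label{cor.maps}\hfill
\begin{enumerate}
\item There is a $G$-equivariant map $\rho:\Ac_\infty\to\WW_\infty^{\oplus\mathbb{N}}$ with $\rho\iota=1$.
\item For $X=\Ac_\infty$ or $\VV_\infty$, there is a $G$-equivariant map $j_X:X\to\WW_\infty^{\oplus\mathbb{N}}$ whose kernel is the module $X^\ab$ of $\SL_2(\Ap)$-invariants.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The map $\iota$ is injective on $\psi$-coinvariants, and $(L/\Oc)^{\oplus\mathbb{N}}$ is an injective $\Oc$-module. So $a_1$ extends along $\iota$ to a map $\mu$ on $(\Ac_\infty)_\psi$. The corresponding $\rho$ satisfies $a_1\rho\iota=a_1$, and hence $\rho\iota=1$.

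(2) The torsion module $X_\psi$ is countably generated, so it admits an injection $\mu$ into $(L/\Oc)^{\oplus\mathbb{N}}$. Let $j_X$ be the corresponding map. Its kernel contains $X^\ab$, because $\WW_\infty$ is non-degenerate. By exactness, the kernel has zero $\psi$-coinvariants, and therefore so does its image in $X/X^\ab$. That image is non-degenerate by Lemma \ref{lem.ihara} or Corollary \ref{cor.ab}, so it is zero by Lemma \ref{lem.global}.
\end{proof}

\subsection{The embeddings}\label{ss.proofA}

\begin{proof}[Proof of Theorem \ref{thmA}]
We pass between Banach spaces and torsion modules as in \S\ref{ss.banach}. Part (3) is Proposition \ref{prop.iota} together with Corollary \ref{cor.maps}(1).

For (1), let $j=j_{\VV_\infty}$, let $\ell_0$ be as in Corollary \ref{cor.ab}, and put
\[ \Theta=(1-\iota\rho)\JL_{\ell_0}+\iota j:\VV_\infty\to\Ac_\infty. \]
Suppose $\Theta f=0$. Then $jf=\rho\Theta f=0$, so $f\in\VV_\infty^\ab$. Thus $\rho\,\JL_{\ell_0}f$ is an $\SL_2(\Ap)$-invariant element of $\WW_\infty^{\oplus\mathbb{N}}$, and so it is zero. This leaves $\JL_{\ell_0}f=\Theta f=0$, whence $f=0$. Therefore $\Theta$ is injective, and it defines an isometric embedding $\VV\hookrightarrow\Ac$.

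For (2), the map $j_{\Ac_\infty}$ embeds $\Ac/\Ac^\ab$ isometrically in $c_0(\WW)$, which embeds isometrically in $\VV$ by Lemma \ref{lem.W}(4).

It remains to consider a continuous $G$-equivariant linear map $\Xi:\Ac\to\VV$. We claim that $\alpha=a_0\circ\Xi$ is zero. By Lemma \ref{lem.density}, it suffices to check this on each summand $\pi^p$ of $\Ac^\cl\otimes\Lbar$. By Proposition \ref{prop.qexp}(1), $\alpha$ is invariant under $\bn(\Ap)$ and $\bt(\Delta)$. For $h\in\pi^p$, the function $y\mapsto\alpha(\bt(y)h)$ therefore factors through the quotient of $\Apx$ by $\Delta$ and an open subgroup, which is a finite ray class group.

Suppose $\alpha\neq0$ on $\pi^p$. Then a suitable Fourier coefficient of these functions is a non-zero linear form on $\pi^p$ that transforms by a finite order character of the upper triangular subgroup. Here we use that the central character of $\pi$ has finite order. So an unramified component $\pi_v$ embeds in the unnormalized induction of a finite order character. The ratio of its Satake parameters then has complex absolute value $q_v^{\pm1}$. For a unitary generic representation this absolute value lies strictly between $q_v^{-1}$ and $q_v$ \cite[Corollary 2.5]{JS}. This contradiction proves the claim.

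Now let $h\in\Ac^\ab$ and $g\in G$. The form $g\,\Xi h$ is fixed by $\bn(\Ap)$, so $a_\xi(g\,\Xi h)=0$ for $\xi\neq0$. Also $a_0(g\,\Xi h)=\alpha(gh)=0$. By Proposition \ref{prop.qexp}(2), $\Xi h=0$.
\end{proof}

\subsection{Completed Hecke algebras and eigenspaces}\label{ss.proofB}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\TT$ be the completion of $\TT'$ acting on $\Ac^K$, and let $\TT_\Oc$ be the completion of $\TT'\otimes\Oc$. The ring $\TT$ is the inverse limit of the finite rings through which $\TT'$ acts on the $\ZZ/p^n$-valued functions on $\Gamma_r\bsl G/K$. So $\TT$ is profinite, and $\TT_\Oc=\TT\widehat{\otimes}_{\ZZ_p}\Oc$ is an inverse limit of $\Oc$-algebras of finite length. Theorem \ref{thmA}(1) gives closed Hecke-equivariant embeddings
\[ \WW^K\subset\VV^K\hookrightarrow\Ac^K, \]
so $\TT_\Oc$ acts on all three spaces.

The action on $\WW^K$ is faithful. Indeed, let $\tau\in\TT_\Oc$ kill $\WW^K$, and write $\tau=\lim\tau_i$ with $\tau_i\in\TT'\otimes\Oc$. Let $\sigma$ be a summand of $\Ac'\otimes\Lbar$ as in Lemma \ref{lem.classical}. The finite dimensional Hecke module $\sigma^K$ embeds in $\WW^K\otimes\Lbar$, so the $\tau_i$ tend to zero on it. Hence $\tau$ kills the dense subspace $(\Ac')^K$, and $\tau=0$.

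Restriction gives continuous maps with dense image from $\TT$ to the completions of $\TT'$ acting on $\VV^K$ and on $\WW^K$. We have just seen that they are injective. Since $\TT$ is compact, they are topological isomorphisms. This proves (1).

For (2), put
\[ P=\Hom_\Oc((\WW^K)^\circ,\Oc)=\Hom_\Oc((\WW^K)_\infty,L/\Oc), \]
with the topology of pointwise convergence. It is a faithful $\TT_\Oc$-module. Choose $S$ and $n$ such that $K$ contains $K^S\prod_{v\in S}K_v(n)$ and $\TT'\otimes\Oc$ contains $\TT^S$. The functionals $a_1\circ\bt(y_i)$ of Lemma \ref{lem.W}(3) define a continuous $\TT_\Oc$-linear map $\TT_\Oc^s\to P$. By that lemma its image separates the points of $(\WW^K)_\infty$, so the image is dense. Both sides are pseudocompact $\Oc$-modules, so the map is surjective and $P$ has the quotient topology. Thus $P$ is finitely generated. Taking $K$-invariants in Theorem \ref{thmA}(3) and dualizing gives the direct summand $\prod_{\mathbb{N}}P$.

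For (3), the character $\chi$ takes values in $\Oc_{\CC_p}$ by compactness, and it extends continuously to $\TT_\Oc$. A finitely generated faithful module over a commutative ring has non-zero fiber at every prime ideal. So there is a non-zero $\Oc$-linear map $P\to\CC_p$ that intertwines the action of $\TT_\Oc$ with $\chi$. Its composite with $\TT_\Oc^s\to P$ is continuous and bounded, so the map itself is continuous and bounded.

An orthonormal basis of $\WW^K$ identifies $P$ with a product of copies of $\Oc$. We see that this map is evaluation at a non-zero element $f\in\WW^K\widehat{\otimes}_L\CC_p$, and $f$ is a $\chi$-eigenvector. By Theorem \ref{thmA}(3), the space
\[ \Ac^K\widehat{\otimes}_L\CC_p=\Cont(D^\times\bsl D_f^\times/K,\CC_p) \]
contains a direct sum of infinitely many copies of the Hecke module $\WW^K\widehat{\otimes}_L\CC_p$. The corresponding copies of $f$ are linearly independent $\chi$-eigenvectors.
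\end{proof}

\begin{remark}
If $\chi$ takes values in a finite extension $E$ of $\QQ_p$, then the $\chi$-eigenspace in $E$-valued functions is already infinite dimensional, as one sees by expanding in a Banach basis of $\CC_p$ over $E$.
\end{remark}

\begin{remark}
Let $K=\prod_v\GL_2(\Oc_v)$ and let $\TT'$ be the full double coset algebra. Then we may take $S=\emptyset$ and $s=1$ above, so that $P$ is cyclic and faithful. In this case the completed Hecke algebra $\TT_\Oc$ is itself a direct summand of the completed homology of $D^\times$, including at the Eisenstein maximal ideals.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a local non-archimedean field}, Russian Math. Surveys 31 (1976).

\bibitem{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, and B.~Schraen, \emph{Gelfand-Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).

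\bibitem{DP} P.~Deligne and G.~Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. 90 (1994).

\bibitem{DR} P.~Deligne and K.~Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem{Diamond} F.~Diamond, \emph{Compactifications of Iwahori-level Hilbert modular varieties}, arXiv:2211.06922.

\bibitem{DLH} A.~Dotto and B.~V. Le Hung, \emph{Gelfand-Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.

\bibitem{EmertonLG} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\QQ}$}, preprint, 2011.

\bibitem{EmertonICM} M.~Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proceedings of the ICM, Seoul, 2014.

\bibitem{EH} M.~Emerton and D.~Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

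\bibitem{EP} M.~Emerton and V.~Pa\v{s}k\={u}nas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, arXiv:1809.06598.

\bibitem{GN} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{Helm} D.~Helm, \emph{Whittaker models and the integral Bernstein center for $\GL_n$}, Duke Math. J. 165 (2016).

\bibitem{HoweThesis} S.~Howe, \emph{Overconvergent modular forms and the $p$-adic Jacquet-Langlands correspondence}, PhD thesis, University of Chicago, 2017.

\bibitem{Howe} S.~Howe, \emph{The spectral $p$-adic Jacquet-Langlands correspondence and a question of Serre}, arXiv:1806.06807.

\bibitem{HoweKir} S.~Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.

\bibitem{HuWang} Y.~Hu and H.~Wang, \emph{On some mod $p$ representations of quaternion algebra over $\QQ_p$}, arXiv:2201.01464.

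\bibitem{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem{Katz73} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem{Katz75} N.~Katz, \emph{Higher congruences between modular forms}, Ann. of Math. 101 (1975).

\bibitem{Katz78} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

\bibitem{Katz81} N.~Katz, \emph{Serre-Tate local moduli}, in Lecture Notes in Math. 868, Springer, 1981.

\bibitem{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem{Paskunas} V.~Pa\v{s}k\={u}nas, \emph{On some consequences of a theorem of J.~Ludwig}, arXiv:1804.07567.

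\bibitem{Rapoport} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert-Blumenthal}, Compositio Math. 36 (1978).

\bibitem{Ribet} K.~Ribet, \emph{$p$-adic interpolation via Hilbert modular forms}, in Proc. Sympos. Pure Math. 29, Amer. Math. Soc., 1975.

\bibitem{Scholze} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Serre} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).

\end{thebibliography}

\end{document}
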